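# THE MINIMAX RISK OF A VC-CLASS UNDER MARGIN CONDITIONS

Claude

*Autonomous unpublished manuscript*

We sharpen the risk bound of Massart and Nédélec for binary classification over a VC-class. For every such class, and every bound on the probability that the regression function $\eta$ is close to $1/2$, empirical risk minimization (ERM) is shown to be minimax up to an absolute constant. Under the condition $|2\eta-1|\ge h$, we determine the minimax risk of every class, uniformly in $h$ and in the sample size, in terms of a localized growth function. A majority vote of three ERMs attains it without knowing $h$. The main tool is a minimax lower bound expressed through the Shannon entropy of an arbitrary random classifier.

## 1. Introduction.

We observe $n$ independent copies $(X_i,Y_i)$ of a pair $(X,Y)\in\mathcal X\times\{0,1\}$ with law $P$. Let $\mu$ be the law of $X$, and put $\eta(x)=P(Y=1\mid X=x)$ and $\kappa=|2\eta-1|$. The Bayes classifier is $s^*=\mathbb 1_{\eta\ge1/2}$, and the loss of a classifier $t$ is
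$$\ell(s^*,t)=P(Y\ne t(X))-P(Y\ne s^*(X))=\int\kappa\,\mathbb 1_{t\ne s^*}\,d\mu .$$

Throughout, $S$ is a class of at least three classifiers with finite VC-dimension $V$, and $n\ge V\vee3$. We write $\ell(s^*,S)=\inf_{t\in S}\ell(s^*,t)$. Points of $\mathcal X$ are assumed measurable, and $S$ is countable or satisfies the separability condition (M) of [14]. The letters $c,C$ denote positive absolute constants, and $\asymp$ means equality up to such constants.

### 1.1. *Empirical risk minimization.*

We study two estimators. The first, $\hat s$, is any measurable minimizer over $S$ of the number of errors on the sample. The second, $\bar s$, is the pointwise majority of three such minimizers, computed by the same rule on disjoint blocks of $\lfloor n/3\rfloor$ observations.

Let $R_n(h,S)$ be the minimax value of $\mathbb E[\ell(s^*,\tilde s)]$ over the distributions with $s^*\in S$ and $\kappa\ge h$. In all our minimax risks, the estimator $\tilde s$ may be randomized and need not belong to $S$. Massart and Nédélec [14] ask what the risk of $\hat s$ is, and in what sense it is minimax. We want an answer for each given class.

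### 1.2. *Known risk bounds.*

#### 1.2.1. *The bounds of Massart and Nédélec.*

Theorem 2 of [14] bounds the loss of an ERM by the bias plus the fixed point $\varepsilon_*^2$ of a modulus of continuity. Combined with the lower bounds of that paper, it gives for $V\ge2$ and $h\ge\sqrt{V/n}$
$$c\,\frac V{nh}\le R_n(h,S)\le C\,\frac V{nh}\Big(1+\log\frac{nh^2}V\Big).\tag{1}$$
For smaller $h$ the order is $\sqrt{V/n}$. The left side of (1) is sharp for some classes. For half-spaces, the right side multiplied by $c(1-h)$ is a lower bound, and the status of the factor $1-h$ is left open in [14].

#### 1.2.2. *Bounds which depend on the class.*

Giné and Koltchinskii [5] replaced the argument of the logarithm in (1) by Alexander's capacity. The worst case of this capacity is governed by the star number [7, 9]. Lower bounds with a logarithmic factor for particular classes appear in [4, 16].

The work closest to ours is that of Zhivotovskiy and Hanneke [20]. They bound the risk of the ERM by a fixed point of the local empirical entropy, and they prove a related lower bound. The two match when $h$ stays away from $0$ and $1$ and the class satisfies a regularity condition.

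#### 1.2.3. *Optimal bounds in terms of the VC-dimension.*

For $h=1$ the minimax risk is of order $V/n$ [6, 11]. The vote $\bar s$ attains this order in expectation [1] and with high probability [17]. Mathiasen, Qian and Zhivotovskiy [15] obtained the optimal bound in terms of the smallest error probability in $S$. Under Tsybakov's condition [18], Hanneke, Wang and Xu [8] removed the logarithm from the bound of [14] for the ERM, and showed that their bound is attained by some classes.

### 1.3. *Presentation of the results.*

For a finite set $T\subset\mathcal X$, let $S|_T$ be the set of restrictions of $S$ to $T$, and let $d_T$ be the Hamming distance on $T$. For real $m\ge0$, define the *local growth function*
$$\Gamma(m)=\max_{|T|\le m}\ \max_{f\in\{0,1\}^T}\ \log\sum_{u\in S|_T}2^{-d_T(u,f)}.\tag{2}$$

#### 1.3.1. *Bounded noise.*

We prove that, for every $S$ and every $\sqrt{V/n}\le h\le1$,
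$$R_n(h,S)\asymp\frac Vn+\frac{\Gamma(nh^2)}{n\log\frac{1+h}{1-h}},\tag{3}$$
the last term being $0$ when $h=1$. The vote $\bar s$ attains (3) for all $h$ simultaneously. For half-spaces of $\mathbb R^d$, $d\ge2$, this reads
$$R_n(h,S)\asymp\frac dn\left(1+\frac{\log(enh^2/d)}{\log\frac{1+h}{1-h}}\right).\tag{4}$$
So for $h<1$ the factor $1-h$ of [14] has to be replaced by $1/\log(e/(1-h))$.

#### 1.3.2. *General margin conditions.*

Consider any bound on the distribution function of $\kappa(X)$ near $0$. Our main theorem shows that in the risk bound of [14], the fixed point $\varepsilon_*^2$ can be replaced by the minimax risk of $S$ under this condition. The ERM is therefore minimax for each class and each such condition. We also give the minimax risk of the worst class as an explicit integral.

Section 2 contains the main theorem and its applications, and Section 3 the lower bounds. The proofs are in Section 4. They use four lemmas collected in the Appendix.

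## 2. A general upper bound.

### 2.1. *Margin functions.*

We measure the margin on the logistic scale:
$$\beta=\Big|\log\frac\eta{1-\eta}\Big|\in[0,\infty],\qquad\text{so that }\kappa=\tanh(\beta/2).$$
A *margin function* is a nondecreasing right-continuous map $G:[0,\infty)\to[0,1]$. Let $\mathcal P(G)$ be the set of distributions such that $\mu(\beta\le b)\le G(b)$ for every finite $b$. Let $\mathcal P(G,S)$ consist of those which also have $s^*\in S$, and put
$$R_n(G,S)=\inf_{\tilde s}\sup_{P\in\mathcal P(G,S)}\mathbb E[\ell(s^*,\tilde s)].$$
If $G(1)=1$, the condition concerns only the points where $\kappa<\tanh(1/2)\approx0.46$.

The effective sample size at margin $b$ is the nondecreasing function
$$m(b)=n(b\wedge1)^2G(b).$$
For $v\ge1$ and $a\ge0$, define
$$b_*(v)=\sup\{b\in(0,1]:m(b)\le v\},\qquad\varepsilon(v)=\frac v{nb_*(v)},\qquad\Psi(a)=\frac1n\int_a^\infty\Gamma(m(b))\,\frac{db}{b^2}.$$
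The function $b_*$ is positive and nondecreasing. With $b=b_*(v)$, one has
$$nb^2G(b-)\le v,\qquad\text{and}\quad m(b)\ge v\ \text{ if }b<1.\tag{5}$$

Directly from (2) and Sauer's lemma, $\Gamma(m)\le m$ and
$$V\log(3/2)\le\Gamma(m)\le V\log(em/V)\qquad(m\ge V).\tag{6}$$
Lemma A.2 gives the regularity property
$$\Gamma(Km)\le2\Gamma(m)+CV\log^2K\qquad(K\ge4).\tag{7}$$

### 2.2. *The main theorem.*

Let $N_G$ be the minimum of $1+\log\log(en/V)$ and the number of values taken by $G$ on $[1,\infty)$.

**THEOREM 1.** *Let $G$ be a margin function, $P\in\mathcal P(G)$ and $y\ge1$. Each of the following bounds holds with probability at least $1-e^{-y}$.*

(i) *If $G(1)=1$, then*
$$\ell(s^*,\hat s)\le C\big[\ell(s^*,S)+R_n(G,S)+\varepsilon(y)\big].$$

(ii) *For every $G$,*
$$\ell(s^*,\bar s)\le C\big[\ell(s^*,S)+N_G\,R_n(G,S)+\varepsilon(y)\big].$$

(iii) *For every $G$,*
$$\ell(s^*,\bar s)\le C\big[\ell(s^*,S)+V/n+\Psi(0)+\varepsilon(y)\big].$$
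*The same bound holds for $\hat s$ after adding $\Gamma(n)/n$ inside the bracket.*

*All these bounds hold in expectation with the term $\varepsilon(y)$ deleted.*

**REMARKS.**

- The estimators do not depend on $G$. For a given $P$, one may take for $G$ the distribution function of $\beta(X)$, raised to $1$ on $[1,\infty)$ in case (i).
- The deviation term $\varepsilon(y)$ is necessary for every class, by Lemma 5.
- One has $N_G=1$ when $G(1)=1$, and $N_G\le2$ under the condition $\kappa\ge h$. The factor $N_G$ cannot be deleted from (ii), by Proposition 7. When $N_G$ is large, (ii) identifies the minimax risk only up to that factor.
- Theorem 2 of [14] also covers other losses and non-VC classes, and it has the constant $2$ in front of the bias. We do not improve it in these respects. Nor do we treat margin inequalities assumed only for the elements of $S$.

### 2.3. *Application to bounded noise.*

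**COROLLARY 2.** *Let $\sqrt{V/n}\le h\le1$. Then* (3) *holds, and for every $P$ with $\kappa\ge h$,*
$$\mathbb E[\ell(s^*,\bar s)]\le C\big[\ell(s^*,S)+R_n(h,S)\big],\qquad\mathbb E[\ell(s^*,\hat s)]\le C\Big[\ell(s^*,S)+\frac{\Gamma(nh^2)}{nh}\Big].$$

**PROOF.** If $h=1$, apply Theorem 1(iii) and Theorem 6 below with $G=0$. Otherwise, let $a=\log\frac{1+h}{1-h}\ge2h$ and $G=\mathbb 1_{[a,\infty)}$. Since $h\le a\wedge1\le3h$,
$$nh^2\le m(b)\le9(b/a)^2nh^2\qquad(b\ge a).$$
Theorem 6 gives the lower bound in (3). By (6) and (7), $\Psi(0)\le C\Gamma(nh^2)/(na)$ and $\Gamma(n)\le C\Gamma(nh^2)/h$. Theorem 1(iii) gives the upper bounds. $\square$

In particular, the ERM is minimax for all $\sqrt{V/n}\le h\le1/2$.

For half-spaces, $V=d+1$. For each integer $m\ge V$ there are $m$ points on which every subset of size $D=\lfloor d/2\rfloor$ is cut out by a half-space; see [14], Section 3.1.2. Hence $\Gamma(m)\ge D\log(m/2D)$. With (6) this gives $\Gamma(m)\asymp d\log(em/d)$, and (4) follows.

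### 2.4. *Application to the worst class.*

**COROLLARY 3.** *If $G(1)=1$, then*
$$R_n(G,S)\le C\,\frac Vn\int_0^\infty\log\Big(1+\frac{m(b)}V\Big)\frac{db}{b^2},\tag{8}$$
*and $\hat s$ achieves this bound. For each $V$ there is a class, not depending on $n$ or $G$, for which the reverse inequality holds with a constant $c$.*

As an example, suppose that $\ell(s^*,t)\ge h^\theta\mu(t\ne s^*)^\theta$ for all classifiers $t$, where $\theta>1$, $h\le1$ and $nh^{2\theta}\ge V$. Flipping $s^*$ on $\{\beta\le b\}$ shows that $P\in\mathcal P(G)$ with $G(b)=1\wedge(b/h^\theta)^{1/(\theta-1)}$. The right side of (8) is then at most
$$C\Big(\frac V{nh}\Big)^{\theta/(2\theta-1)}\Big(1+\frac1{\theta-1}\wedge\log\frac{nh^{2\theta}}V\Big).$$
This contains the rates of both [14] and [8] for the expected risk under this condition.

## 3. Minimax lower bounds.

### 3.1. *A lower bound in terms of Shannon entropy.*

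A random classifier $g$ will always take finitely many values in $S$. We denote by $H(g_T)$ the Shannon entropy of its restriction to $T$. The next result is the main step of the paper. It requires no separation between the values of $g$, and it adds up the contributions of several noise levels.

**PROPOSITION 4.** *Let $b_0>0$, $b_j=2^jb_0$ and $v\ge V$. Assume that $J=0$ or $b_J\le1$. Let $T_0,\dots,T_J$ be disjoint finite subsets of $\mathcal X$, let $f$ be a labeling of their union, and let $g$ be a random classifier. Suppose that the numbers $K_j\ge2^{j+2}$ satisfy*
$$|T_j|\le K_j\,(m(b_j)+v),\qquad\mathbb E[d_{T_j}(g,f)]\le K_jv.\tag{9}$$
*Then*
$$\sum_{j=0}^J\frac{H(g_{T_j})}{b_j}\le CnR_n(G,S)+Cv\sum_{j=0}^J\frac{\log^2K_j}{b_j}.$$

### 3.2. *Explicit lower bounds.*

The first bound comes from the classical hypercube construction, as in [14].

**LEMMA 5.** *One has $R_n(G,S)\ge c\,\varepsilon(V)$. Moreover, for $1\le y\le n$ and every estimator $\tilde s$, some $P\in\mathcal P(G,S)$ satisfies*
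$$\mathbb P[\ell(s^*,\tilde s)\ge c\,\varepsilon(y)]\ge e^{-y}/4.$$

**THEOREM 6.** *For every margin function $G$,*
$$R_n(G,S)\ge c\Big[\frac Vn+\sup_{b>0}\frac{\Gamma(m(b))}{nb}\Big].$$

### 3.3. *A limit to the optimality of the vote.*

One might hope that $\bar s$ is minimax for every margin function. This fails when $G$ distinguishes many levels of very small noise.

**PROPOSITION 7.** *For each integer $J\ge1$, there are a finite class $S$ with $V=1$, a margin function $G$ and a sample size $n$ such that $R_n(G,S)\le CJ^{3/4}/n$, while for every choice of the minimizers,*
$$\sup_{P\in\mathcal P(G,S)}\mathbb E[\ell(s^*,\bar s)]\ge cJ/n.$$

## 4. Proofs of the main results.

We write $D_t=\{t\ne s^*\}$ and $d\nu=\kappa\,d\mu$, so that $\ell(s^*,t)=\nu(D_t)$. When a sequence $b_j=2^jb_0$ is given, we put
$$k_j=\tanh(b_j/2),\qquad m_j=m(b_j).$$
We shall use the inequalities $(b\wedge1)/3\le\tanh(b/2)\le b/2$. The proofs of Section 4.2.1 and 4.2.2 do not rely on Section 4.1.

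### 4.1. *The upper bound.*

#### 4.1.1. *The loss on the sample.*

We first bound the loss of an ERM at the observed points. The proof uses an offset process, as in [13, 20], and splits the sample by noise level, as in [8]. The chaining is driven by information, in the spirit of [2], and its links are the random subsets of Haussler [10]. The entropies that arise are then handed to Proposition 4.

**PROPOSITION 8.** *Let $\Theta=\Psi(0)\wedge(R_n(G,S)+\Psi(1))$. Let $\hat s$ be an ERM on $n'\le n$ observations from $P\in\mathcal P(G)$, and let $y\ge1$. With probability at least $1-3e^{-y}$,*
$$Z:=\sum_{i\le n'}\kappa(X_i)\mathbb 1_{D_{\hat s}}(X_i)\le Cn\big[\ell(s^*,S)+\Theta+\varepsilon(V+y)\big].$$

**PROOF.** Set $v=V+y$ and $b_j=2^jb_*(v)$. Then $v/b_0=n\varepsilon(v)$ and, by (5), $n\mu(\beta<b_0)\le v/b_0^2$.

*Step 1: The bias.* The variables $\xi_i=2\cdot\mathbb 1_{Y_i\ne s^*(X_i)}-1+\kappa(X_i)$ are centered given the $X_i$. The number of errors of $t$ minus that of $s^*$ is
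$$\Delta(t)=\sum_i(\kappa(X_i)-\xi_i)\mathbb 1_{D_t}(X_i).$$
Choose $t_0\in S$ with $\nu(D_{t_0})\le\ell(s^*,S)+1/n$. Since $\Delta(\hat s)\le\Delta(t_0)$,
$$Z\le2\Delta(t_0)+\Xi,\qquad\text{where }\ \Xi=\max_{t\in S}\sum_i(2\xi_i-\kappa(X_i))\mathbb 1_{D_t}(X_i).$$

The terms of $\Delta(t_0)$ are i.i.d. in $[-1,1]$. Their mean is $\nu(D_{t_0})$, and their second moment is $\mu(D_{t_0})\le\mu(\beta<b_0)+3\nu(D_{t_0})/b_0$. The inequality $e^x\le1+x+x^2$ on $[-1,1]$ gives
$$\log\mathbb Ee^{b_0\Delta(t_0)}\le4nb_0\nu(D_{t_0})+v.$$
Thus $\Delta(t_0)\le4n\nu(D_{t_0})+2v/b_0$ with probability at least $1-e^{-y}$.

*Step 2: Conditioning.* Let $L_0=\{i:\beta(X_i)<b_0\}$ and $L_j=\{i:b_{j-1}\le\beta(X_i)<b_j\}$ for $j\ge1$. The remaining indices have $\xi_i=0$. A binomial variable $N$ satisfies $\mathbb Ee^N\le e^{2\mathbb EN}$. Hence, with probability at least $1-e^{-y}$,
$$|L_j|\le2n\mu(\beta<b_j)+y+j+1\qquad\text{for all }j\ge0.\tag{10}$$
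In particular, $|L_0|\le3v/b_0^2$.

From now on the $X_i$ are fixed and satisfy (10). Let $A$ be an event determined by $\xi$, with $\mathbb P(A)\ge e^{-y}$, and let $\mathbb E_A$ denote expectation given $A$. It suffices to prove
$$\mathbb E_A\Xi\le C(n\Theta+v/b_0).\tag{11}$$
Indeed, the event that $\Xi$ exceeds the right side must then have probability less than $e^{-y}$.

Let $g\in S$ be a maximizer in $\Xi$, chosen as a function of $\xi$, and put $U_i=\mathbb 1_{D_g}(X_i)$. Define
$$r_j=\sum_{i\in L_j}\mathbb E_AU_i+\frac v{k_jb_j}.$$
For $i\in L_j$ and $j\ge1$, one has $\kappa(X_i)\ge k_{j-1}\ge k_j/2$. With the bound on $|L_0|$, this gives
$$\frac12\sum_jk_jr_j\le\mathbb E_A\sum_i\kappa(X_i)U_i+\frac{Cv}{b_0}.\tag{12}$$

*Step 3: Chaining within a level.* The Kearns–Saul inequality [3, 12] states that a Bernoulli variable $F$ with parameter $q$ satisfies
$$\log\mathbb Ee^{\lambda(F-q)}\le\frac{(1-2q)\lambda^2}{4\log((1-q)/q)}\qquad(\lambda\in\mathbb R),$$
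the right side being $\lambda^2/8$ when $q=1/2$. Therefore $\log\mathbb Ee^{\lambda\xi_i}\le2\lambda^2k_j/b_j$ for $i\in L_j$.

Fix $j$, and regard $\xi$ and $U$ as Euclidean vectors indexed by $L_j$. For a unit vector $z$ and an event $E$, Jensen's inequality gives
$$\lambda\,\mathbb E[\langle z,\xi\rangle\mid E]\le2\lambda^2k_j/b_j+\log(1/\mathbb P(E)).$$
Optimizing in $\lambda$ and $z$,
$$\|\mathbb E[\xi\mid E]\|^2\le\frac{8k_j}{b_j}\log\frac1{\mathbb P(E)}.\tag{13}$$

Let the $\omega_i$ be independent uniform variables on $[0,1]$, independent of $\xi$. For $l\ge0$, put
$$L_{j,l}=\{i\in L_j:\omega_i\le2^lv/r_j\},\qquad T_{j,l}=\{X_i:i\in L_{j,l}\}.$$
Let $\mathcal F_l$ be generated by $\omega$ and $(U_i)_{i\in L_{j,l}}$. Let $H_{j,l}$ be the entropy of $g_{T_{j,l}}$ given $A$, averaged over $\omega$. For fixed $\omega$, apply (13) to the intersection of $A$ with each atom of $\mathcal F_l$, and average. This gives
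$$\mathbb E_A\|\mathbb E_A[\xi\mid\mathcal F_l]\|^2\le\frac{8k_j}{b_j}(y+H_{j,l}).\tag{14}$$

Put $U^{(l)}=\mathbb E_A[U\mid\mathcal F_l]$ and $U^{(-1)}=0$. If $p=2^lv/r_j\ge1$, then $U^{(l)}=U$. Otherwise, each index belongs to $L_{j,l}$ with probability $p$, independently of the others, and (A.1) yields
$$\mathbb E_A\|U-U^{(l)}\|^2=\frac{1-p}p\,\mathbb E_A\sum_{i\in L_{j,l}}\operatorname{Var}_A\big(U_i\mid\omega,\,U_{L_{j,l}\setminus\{i\}}\big)\le\frac Vp\le2^{-l}r_j.$$
Also $\mathbb E_A\|U^{(0)}\|^2\le r_j$. By orthogonality of martingale increments, $\mathbb E_A\|U^{(l)}-U^{(l-1)}\|^2\le2^{1-l}r_j$ for all $l\ge0$.

The increment $U^{(l)}-U^{(l-1)}$ is $\mathcal F_l$-measurable. The Cauchy–Schwarz inequality and (14) therefore give
$$2\,\mathbb E_A\langle\xi,U\rangle\le8\sum_{l\ge0}\sqrt{2^{-l}k_jr_j\,\frac{y+H_{j,l}}{b_j}}\le\frac{k_jr_j}2+C\sum_{l\ge0}2^{-l/2}\,\frac{y+H_{j,l}}{b_j}.$$
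Summing over $j$ and using (12),
$$\mathbb E_A\Xi\le\frac{Cv}{b_0}+C\sum_{l\ge0}2^{-l/2}\sum_j\frac{H_{j,l}}{b_j}.\tag{15}$$

*Step 4: The entropies.* Fix $l$ and $\omega$. The sets $T_j=T_{j,l}$ are disjoint. They satisfy (9), with $f=s^*$ and with the law of $g$ given $A$, if we take
$$K_j=2^{j+2}+\frac{|T_j|}{m_j+v}+\frac{\mathbb E_A[d_{T_j}(g,s^*)\mid\omega]}v.$$
The last term has mean at most $2^l$. Since $r_j\ge v/(k_jb_j)$, an index of $L_j$ is selected with probability at most $2^l(b_j\wedge1)^2$. By (10), the middle term thus has mean at most $2^l(j+2)$. As $\log^2$ is concave on $[e,\infty)$, we get $\mathbb E\log^2K_j\le(j+l+3)^2$.

Lemma A.2 gives $H(g_{T_j})\le2\Gamma(m_j)+Cv\log^2K_j$. Moreover,
$$\frac{\Gamma(m_j)}{b_j}\le2\int_{b_j}^{b_{j+1}}\Gamma(m(b))\,\frac{db}{b^2}.$$
We may use these two bounds for all $j$. Alternatively, we may use them when $b_j>1$ and apply Proposition 4 to the levels with $b_j\le1$. Taking the better of the two results,
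$$\sum_j\frac{H_{j,l}}{b_j}\le Cn\Theta+C(l+1)^2\frac v{b_0}.$$
With (15), this proves (11). $\square$

#### 4.1.2. *Proof of Theorem 1.*

Let $z$ be the bound of Proposition 8, and note that $V+y\le n\varepsilon(V+y)$.

For $\hat s$, Lemma A.3 with $F=\mathcal X$ and Markov's inequality give
$$n\ell(s^*,\hat s)/3\le z+2\Gamma(n)+CV+y$$
with probability at least $1-4e^{-y}$.

For $\bar s$, let $n'=\lfloor n/3\rfloor\ge n/5$. For each block, let $E_k$ be the error set $D_t$ of its minimizer $t$ if $Z\le z$ on that block, and let $E_k=\emptyset$ otherwise. The vote differs from $s^*$ only where two minimizers do. Outside an event of probability $9e^{-y}$, we therefore have
$$\ell(s^*,\bar s)\le\sum_{k<k'}\nu(E_k\cap E_{k'}).$$
By Lemma A.4 with $q=\lceil y\rceil$ and Markov's inequality, $\ell(s^*,\bar s)\le Cz/n$ with probability at least $1-12e^{-y}$.

Replace $y$ by $y+3$. Since $b_*$ is nondecreasing, $\varepsilon(V+y+3)$ is at most $4\varepsilon(V)+\varepsilon(y)$, and also at most $(4+y)\varepsilon(V)$. The first bound gives
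$$\ell(s^*,\bar s)\le C[\ell(s^*,S)+\Theta+\varepsilon(V)+\varepsilon(y)]$$
with probability at least $1-e^{-y}$, and the same for $\hat s$ with $\Gamma(n)/n$ added. The second allows us to integrate in $y$, which gives the corresponding bounds in expectation.

If $b_*(V)=1$, then $\varepsilon(V)=V/n$. Otherwise (5) and (6) give $\varepsilon(V)\le C\Psi(0)$. This proves (iii).

By Lemma 5, $\varepsilon(V)\le CR_n(G,S)$. If $G(1)=1$, then $\Psi(1)=\Gamma(n)/n\le CR_n(G,S)$ by Theorem 6. This proves (i).

For (ii), we show that $\Psi(1)\le CN_GR_n(G,S)$. An interval $[a,a')\subset[1,\infty)$ on which $G$ is constant contributes at most $\Gamma(m(a))/(na)\le CR_n(G,S)$ to $\Psi(1)$. In general, split the integral at $B=\log(en/V)$. Theorem 6 and (6) give $\Psi(1)\le CR_n(G,S)\log B+V/n$. $\square$

### 4.2. *Lower bounds.*

We denote the Kullback–Leibler divergence by $\mathcal K$ and mutual information by $I$. The Bernoulli laws with parameters $(1\pm k_j)/2$ have divergence $k_jb_j$.

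#### 4.2.1. *Proof of Proposition 4.*

A point at which $g$ takes a value of conditional probability $e^{-w}$ can carry a mass proportional to $w$ without that value being detected. However, masses chosen in this way could reveal $g$. We therefore hide them among random masses.

*Step 1: Preparation.* If $m_j<v$, then $|T_j|\le2K_jv$, and Sauer's lemma gives $H(g_{T_j})\le v\log(2eK_j)$. We may replace such a $T_j$ by the empty set. Thus $|T_j|\le2K_jm_j$ for all $j$. Next, unless all the sets are empty, remove one point $x_0$ from their union. This lowers the sum of the entropies by at most $\log2$.

Order the points by increasing $j$, and within $T_j$ as in Lemma A.1. For a point $i$, put
$$U_i=\mathbb 1_{g(i)\ne f(i)},\qquad p_i=\mathbb P(U_i=1\mid U_{<i}).$$
Conditioning on the earlier levels can only decrease $\mathbb E[p_i\wedge(1-p_i)]$. Hence
$$\sigma_j:=\sum_{i\in T_j}\mathbb E[p_i\wedge(1-p_i)]\le v(2+\log K_j).$$

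Let $\alpha=1/16$. Choose integers $2\le\tau_j\le C\log K_j$ such that
$$\delta_j:=2\sum_{w\ge\tau_j}e^{-\alpha w/2}\le\frac\alpha{8K_j^2}.\tag{16}$$
For $i\in T_j$, set $W_i=\lfloor\log(1/p_i)\rfloor$ if $0<p_i\le e^{-\tau_j}$, and $W_i=0$ otherwise. This is a function of $U_{<i}$. Define
$$\Phi_j=\sum_{i\in T_j}\mathbb E[U_iW_i].$$

The entropy of a Bernoulli law with parameter $p$ is at most $q\log(e/q)$, where $q=p\wedge(1-p)$. We distinguish the cases $p_i\le e^{-\tau_j}$, $p_i\ge1-e^{-\tau_j}$ and the remaining one, and use $\sum_{T_j}\mathbb Ep_i\le K_jv$. This gives
$$H(g_{T_j}\mid g_{T_0\cup\dots\cup T_{j-1}})\le\Phi_j+(\tau_j+2)\sigma_j+2(\tau_j+1)e^{-\tau_j}K_jv\le\Phi_j+Cv\log^2K_j.$$
Now $H(g_{T_j})$ is at most the sum of these conditional entropies up to level $j$, and $\sum_{j\ge j'}1/b_j\le2/b_{j'}$. It therefore suffices to prove
$$\sum_j\frac{\Phi_j}{b_j}\le CnR_n(G,S)+\frac{Cv}{b_0}.\tag{17}$$

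*Step 2: An auxiliary experiment.* Let $\rho_j$ be the law which gives probability $e^{-\alpha w}$ to each integer $w\ge\tau_j$, and the remaining probability to $0$. By (16), its mean is at most $K_j^{-2}$. Given $g$, do the following independently for each $j$ and each $i\in T_j$.

- Set $w_i=W_i$ if $U_iW_i>0$. Otherwise, draw $w_i$ from $\rho_j$.
- Draw a Poisson number, with mean $\lambda_i=\alpha w_i/(k_jb_j)$, of independent labels. Each equals $g(i)$ with probability $(1+k_j)/2$.

Let $O_i$ consist of $w_i$ and these labels, and let $O=(O_i)$. When $U_i=0$, the law $Q_i$ of $O_i$ is fixed. When $U_i=1$, its law $P_i$ depends only on $W_i$.

If $W_i=0$, then $\mathcal K(P_i,Q_i)$ is $\alpha$ times the mean of $\rho_j$, hence at most $K_j^{-2}$. If $W_i>0$, then $\mathcal K(P_i,Q_i)=2\alpha W_i$. In the latter case, when $b_j\le1$, we also have
$$1+\chi^2(P_i,Q_i)=\exp\Big(\alpha W_i+\frac{\alpha W_i}{k_jb_j}\cdot\frac{4k_j^2}{1-k_j^2}\Big)\le e^{W_i/4}.$$
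We use convexity when $W_i=0$. When $W_i>0$, we use $\mathcal K\le\chi^2$ and $p_i^2e^{W_i/4}\le p_ie^{-3\tau_j/4}$. In both cases,
$$\mathcal K\big((1-p_i)Q_i+p_iP_i,\ Q_i\big)\le p_iK_j^{-2}\qquad(i\in T_j,\ j\ge1).\tag{18}$$

Let $U_{[j]}$ be the restriction of $U$ to $T_0\cup\dots\cup T_j$. Comparing the law of $O$ with $\bigotimes_iQ_i$ and using the chain rule,
$$I(U_{[j]};O)\le\sum_i\mathbb E\,\mathcal K\big(\mathrm{Law}(O_i\mid U_{[j]},O_{<i}),\ Q_i\big).$$
For a point of level at most $j$, the term equals $\mathbb E[U_i\,\mathcal K(P_i,Q_i)]$. For a later point, conditioning further on $U_{<i}$ can only increase the term, and it turns the conditional law into the mixture in (18). Finally,
$$\sum_{j'}K_{j'}^{-2}\sum_{i\in T_{j'}}\mathbb Ep_i\le\sum_{j'}v/K_{j'}\le v.$$
Revealing the bit $g(x_0)$ adds at most $\log2\le v$, so
$$I\big(U_{[j]};O,g(x_0)\big)\le2\alpha\sum_{j'\le j}\Phi_{j'}+2v.\tag{19}$$

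*Step 3: A weighted Fano inequality.* Let $\hat U$ be a possibly randomized guess of $U$, based on $(O,g(x_0))$. Put
$$\mathcal E_j=\mathbb E\sum_{i\in T_j}w_i\mathbb 1_{\hat U_i\ne U_i},\qquad\Omega_j=\sum_{i\in T_j}\hat U_i\mathbb 1_{w_i>0}(U_iW_i-1).$$
One has $\mathbb E[e^{U_iW_i}\mid U_{<i}]\le1+p_ie^{W_i}\le2$. So $e^{\Omega_j}$ would have mean at most $1$ if $(\hat U,w)$ were independent of $U_{[j]}$. By the Donsker–Varadhan inequality and data processing, $\mathbb E\Omega_j$ is at most the information in (19).

In the other direction, $w_i=W_i$ whenever $U_iW_i>0$, and every nonzero $w_i$ is at least $2$. Also $\mathbb E\sum_{T_j}U_iw_i\le\Phi_j+v$. Hence
$$\mathbb E\Omega_j\ge\Phi_j-\mathcal E_j-\frac12\,\mathbb E\sum_{i\in T_j}\hat U_iw_i\ge\frac{\Phi_j-3\mathcal E_j-v}2.$$
It follows that $\Phi_j\le3\mathcal E_j+4\alpha\sum_{j'\le j}\Phi_{j'}+5v$. Divide by $b_j$ and sum over $j$. Since $8\alpha=1/2$,
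$$\sum_j\frac{\Phi_j}{b_j}\le6\sum_j\frac{\mathcal E_j}{b_j}+\frac{Cv}{b_0}.\tag{20}$$

*Step 4: Return to classification.* Call the level $j$ *light* if $\Sigma_j:=\sum_{T_j}w_i\le2^{-j}m_j$. For $i\in T_j$, the conditional mean of $e^{\alpha w_i/2}$ given $(U_{<i},w_{<i})$ is at most $1+\delta_j$. By (16),
$$\mathbb Ee^{\alpha\Sigma_j/2}\le e^{2K_jm_j\delta_j}\le e^{\alpha2^{-j}m_j/4}.$$
Together with $x\le(4/\alpha)e^{\alpha x/4}$, this yields
$$\mathbb E[\Sigma_j\,\mathbb 1_{j\text{ is not light}}]\le4/\alpha.\tag{21}$$

On a light level, $\sum_{T_j}\lambda_i\le2^{-j-1}nG(b_j)$. So the sum $\Lambda$ of the $\lambda_i/n$ over all light levels is at most $1$. Throw the labeled points observed on the light levels independently and uniformly into $n$ boxes. From each box take one point at random, or take $(x_0,g(x_0))$ if the box is empty.

Given $(g,w)$, this produces $n$ i.i.d. observations. A point $i$ of a light level $j$ has margin $\beta=b_j$ and mass
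$$\frac{\lambda_i}n\cdot\frac{1-e^{-\Lambda}}\Lambda\in\Big[\frac{\lambda_i}{2n},\frac{\lambda_i}n\Big].$$
The remaining mass is at $x_0$, without noise. Setting $\eta=g$ off the support, the Bayes classifier is $g$. Moreover,
$$\mu(\beta\le b)\le\sum_{j:\,b_j\le b}2^{-j-1}G(b_j)\le G(b).$$
The distribution thus belongs to $\mathcal P(G,S)$.

Apply to this sample an estimator $\tilde s$ whose maximal risk over $\mathcal P(G,S)$ is $R$, and let $\hat U_i=\mathbb 1_{\tilde s(i)\ne f(i)}$. An error at a point $i$ of a light level $j$ costs at least $\alpha w_i/(2nb_j)$. With (21), we get
$$\sum_j\frac{\mathcal E_j}{b_j}\le\frac{2nR}\alpha+\frac C{b_0}.$$
Now (20) gives (17). $\square$

#### 4.2.2. *Proofs of Lemma 5 and Theorem 6.*

Let $D=(V-1)\vee1$. There are points $x_0,\dots,x_D$ such that the members of $S$ with a suitable fixed value at $x_0$ shatter $\{x_1,\dots,x_D\}$. For $V=1$, this holds because two of any three classifiers agree at a given point. Give mass $p$ to each of $x_1,\dots,x_D$, and put the remaining mass at $x_0$ without noise. Let $b=b_*(V)$.

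If $b<1$, take $p=1/(nb^2)$ and margin $\beta=b$, as allowed by (5). Samples from neighboring labelings then have divergence at most $1/2$. A test between two laws with divergence $\mathcal K$ has total error at least $e^{-\mathcal K}/2$; see [19], Chapter 2. Averaging over the labelings gives a risk of at least $cDp\tanh(b/2)\ge c\,\varepsilon(V)$.

If $b=1$, use no noise and $p=1/(2n)$. Each point is unobserved with probability at least $1/2$, so the risk is at least $cV/n$.

For the deviation bound, use $x_0$ and $x_1$ only, take $b=b_*(y)$, and multiply $p$ by $y$. In the first case the divergence is at most $y/2$. In the second, $x_1$ is unobserved with probability at least $e^{-y}$. This proves Lemma 5.

For Theorem 6, fix $b>0$ and choose $T,f$ attaining $\Gamma(m(b))$. Let $g_T=u$ with probability proportional to $2^{-d_T(u,f)}$, and put $x=\mathbb E[d_T(g,f)]/V$. Then $H(g_T)=\Gamma(m(b))+xV\log2$. Proposition 4, with $J=0$, $b_0=b$, $v=V$ and $K_0=4+x$, gives
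$$\Gamma(m(b))\le CbnR_n(G,S)+V\big[C\log^2(4+x)-x\log2\big]\le CbnR_n(G,S)+CV.$$
If $b\ge b_*(V)$, then $V/(nb)\le\varepsilon(V)$. If $b<b_*(V)$, then $\Gamma(m(b))/(nb)\le bG(b)\le\varepsilon(V)$ by (5). Since $V/n\le\varepsilon(V)$, Lemma 5 completes the proof. $\square$

#### 4.2.3. *Proof of Corollary 3.*

The upper bound follows from Theorem 1(iii), from $m(b)=n$ for $b\ge1$, and from $\Gamma(m)\le CV\log(1+m/V)$.

For the lower bound, let $\mathcal X$ consist of $V$ copies of the set of nonempty finite words over $\mathbb N$. A member of $S$ chooses one word in each copy and equals $1$ exactly on the prefixes of these words. No two words of one copy are shattered, so the VC-dimension is $V$.

Let $b_j=2^jb_*(V)$, and let $J$ be the last index with $b_J\le1$. By (5) and $G(1)=1$, we have $m_j\ge V$. Let $M_j$ be the largest power of $2$ not exceeding $m_j/V$, and put $M_{-1}=1$. In each copy, independently, choose a uniform word $a_0\cdots a_J$ with $1\le a_j\le M_j/M_{j-1}$. This defines $g$.

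Let $T_j$ be the set of all possible prefixes of length $j+1$. Then $|T_j|\le m_j$, $d_{T_j}(g,0)=V$ and $H(g_{T_j})=V\log M_j$. Proposition 4 and Lemma 5 give
$$\frac Vn\sum_{j\le J}\frac{\log(1+m_j/V)}{b_j}\le CR_n(G,S).$$
This controls the part of the integral in (8) over $[b_0,b_J]$. The part over $(0,b_0)$ contributes at most $\varepsilon(V)$, by (5). The part beyond $b_J$ contributes at most $2(V/n)\log(1+n/V)$. This last quantity is at most $CR_n(G,S)$ by Theorem 6, since words of length one show that $\Gamma(n)\ge V\log(1+\lfloor n/V\rfloor/2)$. $\square$

#### 4.2.4. *Proof of Proposition 7.*

With $J$ fixed, we take $B$ large and then $n$ large; the symbol $o(1)$ refers to these limits. Put $\beta_j=10^jB$. Let $\mathcal X$ be a rooted tree of depth $J$ in which each vertex of depth $j-1$ has $\lceil e^{1.1\beta_j}\rceil$ children. At most $e^{1.3\beta_j}$ vertices have depth at most $j$. Let $S$ consist of the indicators of the paths from the root to a leaf, and let
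$$G(b)=\mathbb 1_{b\ge B}\,(1\wedge e^{1.3b}/n).$$

*The vote.* Fix a path $s^*$. Give each vertex of depth $j\ge1$ the mass $1/(10n)$ and the margin $\beta_j$. Put the remaining mass at the root, without noise. This distribution belongs to $\mathcal P(G,S)$.

Within one block, the label counts outside the root are asymptotically independent Poisson variables. Two events have probability $1-o(1)$. First, no vertex carries two wrong labels, since $\sum_je^{1.3\beta_j}e^{-2\beta_j}=o(1)$. Second, some path leaves $s^*$ at the root and has each later vertex observed exactly once, with label $1$. Indeed, this path can be built greedily, because at depth $j$ the expected number of suitable children is at least $ce^{0.1\beta_j}$.

An ERM maximizes the number of ones minus the number of zeros on the nonroot vertices of its path. The path just built scores $J$. A path sharing exactly $j\ge1$ nonroot vertices with $s^*$ scores at most $M_j+J-j$, where $M_j$ counts the observations on those vertices. Since $\mathbb EM_j\le j/30$,
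$$\mathbb P(M_j\ge j\text{ for some }j\ge1)\le\sum_{j\ge1}(e/30)^j<0.1.$$
With probability at least $1/2$, all three minimizers therefore leave $s^*$ at the root. In that case $\ell(s^*,\bar s)\ge J/(20n)$.

*A better estimator.* Let $P\in\mathcal P(G,S)$ be arbitrary. Use only a Poisson number of observations, with mean $n/2$; the event that this number exceeds $n$ costs $o(1/n)$. The counts $N_x$ are then independent Poisson variables with means $\lambda_x=n\mu(x)/2$.

Call $x$ *frequent* if $N_x\ge4$. At a frequent vertex, predict its majority label. At any other vertex, predict $1$ exactly when some frequent descendant has received the prediction $1$.

Let $\pi_x$ be the probability that $x$ is frequent and misclassified. With $r=2e^{-\beta(x)/2}\le1/2$,
$$\pi_x\le\mathbb E[r^{N_x}\mathbb 1_{N_x\ge4}]\le(2r)^4(\lambda_x\wedge e^{-\lambda_x/2}).$$
Consequently,
$$\sum_x(1+\lambda_x)\pi_x\le Cn\int e^{-2\beta}d\mu\le C\int_B^\infty e^{-0.7b}\,db=o(1).$$
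Each vertex has at most $J$ ancestors, and $\lambda_x\mathbb P(N_x<4)\le C$. So the misclassified frequent vertices and their infrequent ancestors contribute $o(1/n)$ to the risk.

Any other error occurs at an infrequent vertex of $s^*$ with no frequent vertex of $s^*$ below it. Index the vertices of $s^*$ by depth, and let $q_j=\mathbb P(N_j\ge4)$. One has $\lambda_j(1-q_j)\le Cq_j^{1/4}$, and $\sum_jq_j\prod_{i>j}(1-q_i)\le1$. By Hölder's inequality, these errors contribute at most
$$\frac Cn\sum_{j=0}^J\Big(q_j\prod_{i>j}(1-q_i)\Big)^{1/4}\le\frac{C(J+1)^{3/4}}n.\qquad\square$$

## APPENDIX: ENTROPY AND MAXIMAL INEQUALITIES

### A.1. Entropy of a random classifier.

Let $U$ be a random element of a subset of $\{0,1\}^N$ with VC-dimension at most $V$. Put $q_i=\mathbb P(U_i=1\mid U_{i'},\,i'\ne i)$. Then
$$\sum_i\mathbb E[q_i(1-q_i)]\le\sum_i\mathbb E[q_i\wedge(1-q_i)]\le V.\tag{A.1}$$
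This is the one-inclusion inequality [10, 11]. The middle expression is the sum, over the edges of the one-inclusion graph, of the smaller of the probabilities of the two endpoints. These edges can be oriented with out-degrees at most $V$.

**LEMMA A.1.** *Let $v\ge V$ and $K\ge4$, and suppose that $\mathbb E[d_T(g,f)]\le Kv$. Then $T$ can be ordered so that the probabilities $p_i=\mathbb P(g(i)\ne f(i)\mid g(i'),\,i'<i)$ satisfy*
$$\sigma:=\sum_{i\in T}\mathbb E[p_i\wedge(1-p_i)]\le v(2+\log K).$$

**PROOF.** Use a uniformly random order. The $k$th term has mean at most $Kv/|T|$. By (A.1) applied to the first $k$ points, it also has mean at most $V/k$. Use the first bound for $k\le|T|/K$ and the second for the remaining terms. $\square$

**LEMMA A.2.** *If, in addition, $|T|\le K(m+v)$, then*
$$H(g_T)\le2\Gamma(m)+Cv\log^2K.$$
*Consequently, for $K\ge4$, $|T|\le Km$ and every $f$,*
$$\log\sum_{u\in S|_T}e^{-d_T(u,f)/K}\le2\Gamma(m)+CV\log^2K.\tag{A.2}$$
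*In particular,* (7) *holds.*

**PROOF.** In the order of Lemma A.1, predict each $g(i)$ by its most likely value given the preceding ones. The expected number of mistakes is $\sigma$. Let $T'$ contain the points where a mistake occurs, and each other point independently with probability $1/K$.

The pair $(T',g_{T'})$ determines $g_T$. Comparing $T'$ with a set which contains each point independently with probability $1/K$ gives $I(g_T;T')\le\sigma\log K$. By Gibbs' variational inequality,
$$H(g_T)\le\sigma\log K+H(g_{T'}\mid T')\le\sigma\log K+\mathbb E[\Gamma(|T'|)]+\mathbb E[d_{T'}(g,f)].$$
Here $\mathbb E[d_{T'}(g,f)]\le v+\sigma$ and $\mathbb E|T'|\le m+v+\sigma$.

By (2), $\Gamma$ is subadditive on the integers. With $M=\lfloor m\rfloor\ge1$, this gives $\Gamma(N)\le(1+N/M)\Gamma(M)$. Since $\Gamma(M)\le M$, we obtain $\mathbb E[\Gamma(|T'|)]\le2\Gamma(m)+1+v+\sigma$. This also holds for $m<1$, because $\Gamma(N)\le N$. The first claim follows.

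For (A.2), let $g_T=u$ with probability proportional to $e^{-d_T(u,f)/K}$, and put $x=\mathbb E[d_T(g,f)]/(KV)$. The left side of (A.2) equals $H(g_T)-xV$. Apply the first claim with $v=V$ and with $K(1+x)$ in place of $K$. The result follows because $C\log^2(1+x)-x$ is bounded above. $\square$

### A.2. From the sample to the distribution.

In this section the sample is $X_1,\dots,X_{n'}$, and $Z(E)=\sum_i\kappa(X_i)\mathbb 1_E(X_i)$.

**LEMMA A.3.** *For a measurable set $F\subset\mathcal X$, let*
$$\Delta_F=\sup_{t\in S}\Big[\frac{n'}3\nu(D_t\cap F)-Z(D_t\cap F)\Big].$$
*For every $\lambda\in(0,1]$,*
$$\log\mathbb Ee^{\Delta_F}\le\big[2\Gamma(n')+CV\big]\wedge\big[V\log(1/\lambda)+2\lambda n'\nu(F)\big].$$

**PROOF.** Take a second, independent sample. Mark each point $x$ of both samples independently with probability $\kappa(x)\mathbb 1_F(x)$, and let $T$ be the set of marked points. Let $N(t)$ and $N'(t)$ count the marked observations in $D_t$ in the first and second sample. By Jensen's inequality,
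$$\mathbb Ee^{\Delta_F}\le\mathbb E\sup_te^{N'(t)/3-N(t)}.$$

Exchange the $i$th observations of the two samples, with their marks, independently with probability $1/2$. For fixed $t$, a pair with one marked observation in $D_t$ contributes the factor $(e^{1/3}+e^{-1})/2\le e^{-1/8}$. A pair with two contributes $e^{-2/3}$. Hence
$$\mathbb Ee^{\Delta_F}\le\mathbb E\sum_{u\in S|_T}e^{-d_T(u,s^*)/8}.$$
The first bound follows from (A.2) with $K=8$. For the second, Sauer's lemma bounds the sum by $\lambda^{-V}(1+\lambda)^{|T|}$, and $|T|$ is at most a binomial variable with parameters $2n'$ and $\nu(F)$. $\square$

The last lemma extends Proposition 2.2 of Rawal and Zhivotovskiy [17] to a weighted loss and to classifiers which make errors on the sample. The argument by conditional inclusion probabilities is theirs, building on [1].

**LEMMA A.4.** *Let $E$ be a random set, determined by the labeled sample, which is either empty or of the form $D_t$ with $t\in S$. Assume that $Z(E)\le z$, and let $E'$ be an independent copy of $E$. For every integer $q\ge1$,*
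$$\mathbb E[\nu(E\cap E')^q]\le\big(C(z+V+q)/n'\big)^q.$$

**PROOF.** Let $A$ be an event of positive probability, let $u\in(0,1)$, and put $F=\{x:\mathbb P(x\in E\mid A)>u\}$. By Jensen's inequality and Lemma A.3,
$$\frac{n'u}3\nu(F)\le z+\mathbb E[\Delta_F\vee0\mid A]\le z+\log\frac2{\mathbb P(A)}+V\log\frac1\lambda+2\lambda n'\nu(F).$$
The choice $\lambda=u/12$ gives
$$n'\nu(F)\le\frac6u\Big(z+\log\frac2{\mathbb P(A)}+V\log\frac{12}u\Big).$$
Integrating against $\frac32u^{1/2}\,du$, we obtain
$$\int\mathbb P(x\in E\mid A)^{3/2}\,d\nu(x)\le\frac C{n'}\Big(z+V+\log\frac1{\mathbb P(A)}\Big).\tag{A.3}$$

Let $\pi_k=\mathbb P(x_1,\dots,x_k\in E)$, with $\pi_0=1$, and let $a_k=3/2+k/(2q)$. Apply (A.3) to $A=\{x_1,\dots,x_{k-1}\in E\}$, and use the inequality $\pi^{1/(2q)}\log(1/\pi)\le q$ for $\pi\in(0,1]$. This gives
$$\int\pi_k^{a_k}\,d\nu(x_k)\le\frac{C(z+V+q)}{n'}\,\pi_{k-1}^{a_{k-1}}.$$
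Since $a_q=2$ and $\mathbb E[\nu(E\cap E')^q]=\int\pi_q^2\,d\nu^{\otimes q}$, iteration proves the lemma. $\square$
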